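\documentclass[12pt]{amsart}
\usepackage{times,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Tab}{\mathcal{T}}
\newcommand{\YY}{\mathbf{Y}}
\newcommand{\pl}{\preccurlyeq}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ch}{Ch}

\title[Local limit of Jack-deformed tableaux]{Universal local limit of Jack-deformed\\ Young tableaux of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a random standard Young tableau of a large prescribed shape, distributed according to the branching rule of Jack polynomials. We prove that the relative order of the entries near any box of the liquid region converges to a random linear order on $\Z^2$. The limit depends only on the Jack parameter $\alpha>0$ and on the local slope, and the shapes are only required to be balanced and to have a macroscopic limit. The same method shows that the random Young diagram associated with the restriction of an irreducible Jack character has universal microscopic statistics. The proof is a coupling argument which uses no formula for correlation functions.
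\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Prologue}

We begin with the model and the main statement. The link with Jack characters and the discussion of earlier work are left for Section~\ref{sec:background}.

\subsection{Jack-deformed tableaux}
Fix $\alpha>0$ and set $b=\alpha-1$. A \emph{box} is a point $(i,j)\in\Z^2$, its \emph{content} is $c=\alpha j-i$, and boxes are ordered coordinatewise. Young diagrams are subsets of $\N^2$, where $\N=\{0,1,\dots\}$. For a Young diagram $\lambda$ we write
\begin{equation}\label{eq:Y}
Y_\lambda(z)=\frac{\prod_{\text{addable boxes}}(z-c+b)}{\prod_{\text{removable boxes}}(z-c)}
=z+b-\sum_{r\text{ removable}}\frac{q_r}{z-c_r}.
\end{equation}
The numbers $q_r$ are positive and their sum is $\alpha|\lambda|$, see \cite[Lemma 2.6 and Section 6]{Kerov}.

\begin{definition}
The \emph{Jack tableau} of shape $\lambda$ is the following random standard tableau. The largest entry is written in the removable box $r$ with probability $q_r/(\alpha|\lambda|)$, and the procedure is repeated for $\lambda\setminus\{r\}$.
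\end{definition}

For $\alpha=1$ this is the uniformly random standard tableau. In general, the probability of a tableau is proportional to the product of the corresponding Pieri coefficients of Jack polynomials \cite[Theorem 6.7]{Kerov}.

\begin{example}
For $\lambda=(2,1)$ the entry $3$ lies in the first row with probability $\frac{2\alpha+1}{3\alpha+3}$.
\end{example}

\subsection{Liquid points}\label{sec:liquid}
We draw the box $(i,j)$ as the rectangle with the top vertex $(\alpha j-i,\alpha j+i)$ and the sides $(\alpha,\alpha)$ and $(-1,1)$. The boundary of a diagram becomes the graph of a function with slopes $\pm1$, called its \emph{profile}.

Let $\lambda^{(n)}$ be a diagram with $n$ boxes and put $t=\sqrt{\alpha n}$. We assume that $\lambda^{(n)}$ has $O(t)$ rows and columns, and that its profile, scaled down by the factor $t$, converges uniformly to some function $\Omega$. Then $Y_{\lambda^{(n)}}(tz)/t$ converges in the upper half-plane to
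\[
\YY(z)=z\exp\Big(-\frac12\int\frac{\Omega(u)-|u|}{(u-z)^2}\,du\Big).
\]
A pair $(x,\tau)\in\R\times(0,1)$ is a \emph{liquid point} if the equation
\begin{equation}\label{eq:liquid}
\zeta-(1-\tau)\YY(\zeta)=x
\end{equation}
has a solution with $\Im\zeta>0$. Such a solution is unique (Section~\ref{sec:macro}), and we call $\varphi=\arg\YY(\zeta)\in(0,\pi)$ the \emph{angle} at $(x,\tau)$. The entries smaller than $\tau n$ fill a subdiagram whose boundary has the macroscopic slope $1-2\varphi/\pi$ near the content $xt$.

\subsection{The first main result}
The other main result is Theorem~\ref{theo:second}.

\begin{theorem}[The first main result]\label{theo:first}
For each $\alpha>0$ and $\varphi\in(0,\pi)$ there is a random linear order $\mathcal O_{\alpha,\varphi}$ on $\Z^2$, whose law is translation invariant and continuous in $\varphi$, with the following property.

Let $\Tab_n$ be the Jack tableau of shape $\lambda^{(n)}$ and let $(x,\tau)$ be a liquid point with the angle $\varphi$. Let $\Box_n\in\lambda^{(n)}$ be boxes such that
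\begin{equation}\label{eq:box}
c(\Box_n)/t\to x,\qquad \Tab_n(\Box_n)/n\to\tau\quad\text{in probability}.
\end{equation}
Then for each finite set $F\subset\Z^2$ the relative order of the entries $\Tab_n(\Box_n+e)$, $e\in F$, converges in law to the restriction of $\mathcal O_{\alpha,\varphi}$ to $F$.
\end{theorem}

Condition \eqref{eq:box} only fixes the macroscopic position of $\Box_n$, see Section~\ref{sec:position}. \textbf{The limit does not depend on the shape, no smoothness or speed of convergence is assumed, and there is no averaging over the position of the box.}

Informally, we view the tableau as a process which erodes its shape, and we run two such processes with common clocks. Their difference quickly becomes small. We remove what is left by accelerating, very slightly, whichever process lags behind. The acceleration is spread over many scales, which makes it invisible in total variation.

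\subsection{Overview}
Sections~\ref{sec:erosion}--\ref{sec:proof1} contain the proof of Theorem~\ref{theo:first}. Section~\ref{sec:background} describes the context and states the result on Jack characters, which is proved in Section~\ref{sec:proof2}.

\section{Shapes and their erosion}\label{sec:erosion}

\subsection{Shapes and fields}
A \emph{shape} is a translate of $\lambda\cup(\Z^2\setminus\N^2)$ for some Young diagram $\lambda$. Its maximal boxes are called \emph{peaks}; they correspond to the removable boxes of $\lambda$. Its profile is denoted by $\omega$. A \emph{diagonal} is a set of boxes with a fixed value of $j-i$. For a shape $I$ we define $Y_I$ by the product in \eqref{eq:Y}.

A \emph{state} is a shape $I$ together with a number $T>0$, and its \emph{field} is $Y=Y_I/T$. From now on $q_r$ is minus the residue of the field at the content $c_r$ of a peak $r$. We write $\eta=\Im z$ and
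\[
\psi_z(c)=\Im\frac1{c-z}=\frac{\eta}{|c-z|^2}.
\]
The letters $C,c$ also stand for positive constants when no confusion with contents can arise. We need three elementary facts.

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F1} Removing a peak with the content $c$ multiplies the field by $f(z-c)$, where
\[
f(u)=1+\frac{\alpha}{(u-1)(u+\alpha)}.
\]
The difference $u$ of the contents of two incomparable boxes satisfies $|u|\ge\alpha+1$, hence $f(u)\ge1+c/u^2$.

\item\label{F2} By the partial fraction expansion,
\[
\sum_r q_r\psi_z(c_r)=\Im Y(z)-\eta/T.
\]
For $|z|\le D/2$ the peaks with $|c_r|\ge D$ contribute at most $C(\eta/D)\,|Y(\ii D)|$ to this sum.

\item\label{F3} Up to a real additive constant,
\[
\log Y(z)=\int\frac{1-\omega'(x)}2\Big(\frac1{x-z}-\frac x{1+x^2}\Big)dx.
\]
Hence $|(\log Y)^{(k)}(z)|\le C_k\eta^{-k}$ for $k\geq1$, and $\big|\partial_\eta\log|Y|\big|\le1/\eta$. The two segments of the profile which meet at a peak have widths at least $\min(\alpha,1)$, so for $R\ge1$
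\[
q_r\ge c\,|Y(c_r+\ii)|\ge c\,|Y(c_r+\ii R)|/R.
\]
\end{enumerate}

\subsection{Erosion}
The \emph{erosion} of a state $(I_0,T)$ is the Markov process $(I_s,T-s)$, $0\le s<T$, in which each peak $r$ is removed at the rate $q_r/\alpha$. Its field and its profile are denoted by $Y_s$ and $\omega_s$.

The total rate is the number of remaining boxes of the Young diagram divided by $T-s$. Thus the jump times are distributed as independent uniform points of $[0,T]$. The boxes disappear in the decreasing order of the entries of a Jack tableau, which is independent of these times. A change of $T$ only changes the unit of time.

By \ref{F1} and a partial fraction expansion of $f$, the drift of $Y_s(z)$ for a fixed $z$ equals
\begin{equation}\label{eq:burgers}
Y_s(z)\,\frac{Y_s(z+\alpha)-Y_s(z-1)}{\alpha+1}.
\end{equation}
Indeed, the contribution of the linear part of $Y_s$ cancels with the derivative of the factor $1/(T-s)$.

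\subsection{The field along a characteristic}
We use Freedman's inequality \cite{Freedman} in its continuous-time form. If a martingale starts at $0$, has jumps at most $J$, and has predictable quadratic variation at most $V$, then its absolute value reaches $a$ with probability at most $2\exp(-a^2/(2V+2Ja))$.

\begin{lemma}\label{lem:local}
Let $\eta_0=\Im z_0\ge2$, $w=Y_0(z_0)$ and $w'=Y_0'(z_0)$. Put $z_s=z_0-sw$ and $\eta_s=\Im z_s$. Assume that $\Im w\ge1/K$, $|w|\le K$, and $|1-sw'|\ge1/K$ whenever $s\geq0$ and $\eta_s\ge0$. Then for $\Lambda\ge\Lambda_0(K)$, with probability at least $1-C(\log\eta_0)e^{-c\Lambda}$,
\[
|Y_s(z_s)-w|\le\Lambda^2/\eta_s\qquad\text{for all $s$ such that }\eta_s\ge\Lambda^4.
\]
The constants depend only on $\alpha$ and $K$.
\end{lemma}

\begin{proof}
Put $\Delta_s=Y_s(z_s)-w$, $Z_s=Y_s'(z_s)$ and $\bar Z_s=w'/(1-sw')$. Then $\partial_s\bar Z=\bar Z^2$. By \ref{F3} we have $|w'|\le C/\eta_0$, so $\int|\bar Z|\,ds\le C$.

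Stop as soon as $|\Delta|\ge\Lambda^2/\eta$, or $|Z-\bar Z|\ge\Lambda^3/\eta^2$, or $\eta\le\Lambda^4$. Until then $|Y_s(z_s)|\le C$ and $\int|Z|\,ds\le C$. From \eqref{eq:burgers}, its derivative, and \ref{F3} we obtain
\begin{align*}
d\Delta&=\big(Z\Delta+O(\eta^{-2})\big)\,ds+dN_1,\\
dZ&=\big(Z^2+O(|\Delta|\eta^{-2}+\eta^{-3})\big)\,ds+dN_2,
\end{align*}
where $N_1,N_2$ are martingales.

The removal of $r$ changes $N_k$ by $O(\eta^{1-k}|z-c_r|^{-2})$. By \ref{F2}, the predictable quadratic variation of $N_k$ up to the time $s$ is therefore $O(\eta_s^{-2k})$. Apply Freedman's inequality on each dyadic range of $\eta$. With the stated probability, $|N_k|\le2^k\Lambda\eta^{-k}$ at all times up to the stop.

Gronwall's lemma now gives $|\Delta|\le C\Lambda/\eta$ and $|Z-\bar Z|\le C\Lambda^2/\eta^2$. For large $\Lambda$ this excludes the first two reasons for stopping.
\end{proof}

If $z_0$ moves by $O(1)$, then $w$ changes by $O(1/\eta_0)$, the point $z_s$ moves by $O(1)$, and $Y_s(z_s)$ changes by $O(1/\eta_s)$. Hence a union bound over a net gives the estimate, with another constant, \emph{simultaneously} for all admissible $z_0$ in a region of polynomial size.

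\section{Flat states}\label{sec:flat}

\subsection{Conventions}
In this section and the next one, $W$ is a large parameter and
\[
\ell=\log W,\qquad L=W^{1/3},\qquad R=\ell^{1/20}.
\]
The angle $\varphi$ stays in a fixed compact subset of $(0,\pi)$, and we put
\[
\rho=1-\tfrac2\pi\varphi,\qquad v=\tfrac2\pi\sin\varphi.
\]
We write $X\pl X'$ if $|X|\le\ell^CX'$. A quantity is \emph{negligible} if it is $O(\ell^{-A})$ for each $A$. An event holds \emph{with high probability} if it fails with probability $O(W^{-A})$ for each $A$. Constants may depend on $\alpha$, on the range of $\varphi$, and on the exponent $p$ below.

\begin{definition}
Let $p\ge1$. A state is \emph{$p$-flat with the angle $\varphi$} if
\[
|Y(z)-e^{\ii\varphi}|\le\ell^p/\eta\qquad\text{for }|z|\le W/p,\quad\eta\ge\ell^{2p}.
\]
\end{definition}

For such a state $T\ge cW$ by \ref{F2}. Furthermore,
\begin{equation}\label{eq:height}
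\omega(x)-\omega(0)-\rho x\pl1\qquad\text{for }|x|\le W/(2p).
\end{equation}
Indeed, the left-hand side equals $-\frac2\pi\Im\int_0^x(\log Y-\ii\varphi)\,dz$. Replace the segment by the other three sides of the rectangle of height $W/(2p)$. Flatness bounds the integrand above the height $\ell^{2p}$. Below this height \ref{F3} bounds it by $C+\log(\ell^{2p}/\eta)$.

\subsection{Regular points}
Fix a small constant $\delta>0$. An integer $a$ is \emph{regular} for a state if
\[
|Y(x+\ii R)-e^{\ii\varphi}|\le\delta\qquad\text{for }|x-a|\le R/\delta.
\]
Regularity will be used only through the following property.

\begin{enumerate}[label=(R),leftmargin=*]
\item\label{R} If the top box $\Box$ of the shape on some diagonal has its content within distance $1$ of a regular integer, then there is a peak $r\ge\Box$ with $|c_r-c_\Box|\le R/(2\delta)$ and $q_r\ge c/R$.
\end{enumerate}

To find $r$, climb along the profile from $\Box$. If the ascent were wider than $R/(2\delta)$, then at the height $R$ over its initial part we would find a point with $\arg Y$ within $C\delta$ of $0$ or $\pi$. This contradicts regularity. The bound on $q_r$ comes from \ref{F3}.

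\subsection{Erosion preserves flatness}

\begin{lemma}\label{lem:flat}
Consider the erosion of a $p$-flat state and let $K$ be a constant. There is $p'=p'(p)$ such that, with high probability, for all $s\le KL$:
\begin{enumerate}[label=(\alph*)]
\item\label{a} the state at the time $s$ is $p'$-flat with the same angle;
\item\label{b} $\omega_s(x)-\omega_0(0)-\rho x+vs\pl1$ for $|x|\le W/(2p')$.
\end{enumerate}
Furthermore, for each fixed $s\in[\ell^{3p},KL]$, a fixed integer $a$ with $|a|\le W/(2p')$ is regular at the time $s$ with probability at least $1-\exp(-\ell^{1/90})$.
\end{lemma}

\begin{proof}
Let $|z|\le W/p'$ and $s\le KL$. Assume that $\eta\ge\ell^{2p'}$, or that $\eta>0$ and $s\ge\ell^{3p}$. By Rouch\'e's theorem the equation $z_0-sY_0(z_0)=z$ has a solution $z_0=z+se^{\ii\varphi}+O(\ell^p)$. Flatness and Cauchy's estimate give
\[
w-e^{\ii\varphi}=O(\ell^p/\eta_0),\qquad w'=O(\ell^p/\eta_0^2),
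\]
so Lemma~\ref{lem:local} applies. Its simultaneous version with $\Lambda=\ell^2$ gives \ref{a}. For the last claim, take $\Lambda=R^{1/4}$ and apply the lemma to a net of $O(1)$ points $x+\ii R$. By \ref{F3} this controls the whole segment.

For \ref{b}, let $B_s$ be the sum of $\psi_{\ii L}(c)$ over the boxes with $|c|\le W/(2p')$ which were removed up to the time $s$. By \ref{a} and \ref{F2}, its drift differs from $\alpha^{-1}\sin\varphi$ by a quantity $\pl1/L$. Its jumps and the rate of its quadratic variation are $O(1/L)$. Thus $B_s-s\alpha^{-1}\sin\varphi\pl1$ with high probability.

On the other hand, each box has the area $2\alpha$, so \eqref{eq:height} gives
\[
B_s-\Big(\frac\pi{2\alpha}+O(1/L)\Big)\big(\omega_0(0)-\omega_s(0)\big)\pl1.
\]
These two estimates and \eqref{eq:height} imply \ref{b}.
\end{proof}

\section{Coupling of two erosions}\label{sec:coupling}

\subsection{The reference state}
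Let $\omega^*$ be the continuous function which equals $\rho x+vL$ on $[-W^2,W^2]$, has the slope $-1$ to the left of this interval, and has the slope $1$ to the right. The \emph{reference state} consists of the boxes whose top vertices lie on or below the graph of $\omega^*$, with $T$ chosen so that $|Y(\ii W)|=1$. Integration by parts in \ref{F3} shows that it is $1$-flat with the angle $\varphi$.

For a flat state define
\[
\beta=\int_{|x|\le L^2}\big(\omega(x)-\omega^*(x)\big)\,\psi_{Le^{\ii\varphi}}(x)\,dx.
\]
The state is \emph{aligned} if $|\beta|\le2\pi(\alpha+1)$. In this case $\omega(0)-\omega^*(0)\pl1$ by \eqref{eq:height}.

\begin{proposition}\label{prop:key}
Let $I_s$ be the erosion of an aligned $p$-flat state, and let $I'_s$ be the erosion of the reference state with the same angle. Let $y=\ell^A$, where $A$ is a sufficiently large constant. Restrict both processes to the boxes with $|c|\le y$ and to the times $|s-L|\le y$. Then their laws differ in total variation by at most $C\ell^{-1/8}$.
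\end{proposition}

The proof occupies the rest of this section.

\subsection{The basic inequality}
We couple the processes diagonal by diagonal. On each diagonal both shapes lose their top boxes simultaneously at the smaller of the two rates, and one shape acts alone at the excess rate. We write $I+k$ for the translate of $I$ by $(k,k)$. The same rule couples $I+k$ with $I'$, and $I$ with $I'+k$.

We follow the point
\[
z_s=(L+2y-s)e^{\ii\varphi},\qquad0\le s\le L+y.
\]
Let $\sigma$ be the first time at which one of the processes violates \ref{a} or \ref{b} of Lemma~\ref{lem:flat}. Two more reasons for stopping will be added below. Before $\sigma$, both profiles are within a distance $\pl1$ of $\omega^*-vs$ for $|x|\le W/(2p')$. All nonnegative quantities below are replaced by $0$ from the time $\sigma$ on. This preserves upper bounds on their drifts.

Let $U$ be the set of boxes whose top vertices lie above the graph of $|x|-\theta W$. It is closed upwards. We take the constant $\theta$ so small that, before $\sigma$, the boxes of $I\cap U$ and $I'\cap U$ have $|c|\le W/(4p')$.

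\begin{lemma}\label{lem:basic}
Let $0\le k\le\ell$ be an integer, let $0\le u\le L$, and put $J=I'+k$, $z=z_s+\ii u$ and
\[
M=\sum_{(I\setminus J)\cap U}\psi_z(c).
\]
Before $\sigma$ we have $M\pl1$, and the drift of $M$ is at most
\begin{equation}\label{eq:basic}
\ell^C\Big(\frac M{\eta^2}+\frac LW\Big)-c\,\frac M{\eta^2}\sideset{}{'}\sum q_r.
\end{equation}
The primed sum runs over the peaks $r$ of $I$ with $|c_r-\Re z|\le40\eta$ which lie on diagonals where $J$ is strictly higher than $I$. The same holds with $I$ and $I'$ exchanged.

For $z=z_s$, the signed sum
\[
\bar M=\sum_{I\cap U}\psi_z(c)-\sum_{I'\cap U}\psi_z(c)
\]
has a drift $\pl\eta^{-2}+L/W$, and its predictable quadratic variation grows at the rate $O(1/\eta)$.
\end{lemma}

\begin{proof}
The bound $M\pl1$ follows from the closeness of the profiles. In this proof $Y[\cdot]$ denotes the field of a shape. A subshape of $I$ or of $J$ inherits the value of $T$ from it.

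\smallskip
\emph{The distant boxes.} Put $E=\log\big(Y[J\setminus U]/Y[I\setminus U]\big)$. The profiles of $I\setminus U$ and $J\setminus U$ agree for $|x|\le\theta W/3$. Thus $E$ is analytic for $|z|<\theta W/3$ and real on the real axis, and $|E'|\le C/W$ for $|z|\le D:=\theta W/4$. By \ref{F1},
\begin{equation}\label{eq:E}
E=\log\frac{Y[J]}{Y[I]}+\sum_{(J\setminus I)\cap U}\log f(z-c)-\sum_{(I\setminus J)\cap U}\log f(z-c).
\end{equation}
Flatness and the closeness of the profiles give $E\pl1/|\Im z|$ on the circle $|z|=D$. Near the real axis this follows from the bound on $E'$. On this circle $|z^2-D^2|=2D|\Im z|$. The maximum principle for $(z^2-D^2)E(z)$ therefore yields
\begin{equation}\label{eq:Esmall}
E\pl1/W\qquad\text{for }|z|\le D/2.
\end{equation}

\emph{Comparison of the rates.} Let $\hat I\subset I$ be the shape obtained by deleting $(I\setminus J)\cap U$. The drift of $M$ has three parts: the weighted rate at which $\hat I$ loses boxes, minus the weighted rate at which $I$ loses boxes, plus the effect of the motion of $z$.

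The shape $\hat I$ can lose a box $r$ only if $r$ is a peak of $I$, or a peak of $J$ lying in $U$. If $r$ is a peak of both, this happens at the larger of the two rates.

Suppose that $r\in\hat I$ is a peak of $I$. Then $r$ is incomparable with all boxes of $I\setminus\hat I$, and \ref{F1} gives
\begin{equation}\label{eq:gain}
q_r[\hat I]\ge q_r[I]\Big(1+c\sum_{\Box\in I\setminus\hat I}(c_\Box-c_r)^{-2}\Big).
\end{equation}
Suppose that $r\in\hat I\cap U$ is a peak of $J$ with $|c_r|\le D/2$. In the same way, \eqref{eq:E} gives $q_r[J]\le e^{E(c_r)}q_r[\hat I]$. By \ref{F2}, the remaining peaks of $J$ contribute $O(L/W)$.

We have $\sum_{I\setminus\hat I}|c-z|^{-2}=M/\eta$. So for the peaks in the primed sum the bracket in \eqref{eq:gain} is at least $1+cM/\eta$, and $\psi_z(c_r)\ge c/\eta$. By \ref{F2} and \eqref{eq:Esmall}, the first two parts of the drift add up to at most
\[
\frac1\alpha\Im\big(Y[\hat I](z)-Y[I](z)\big)+\ell^C\frac LW-c\,\frac M{\eta^2}\sideset{}{'}\sum q_r.
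\]

\emph{The motion of $z$.} By \ref{F1} and flatness,
\[
\frac1\alpha\big(Y[\hat I](z)-Y[I](z)\big)-e^{\ii\varphi}\sum_{I\setminus\hat I}(z-c)^{-2}\pl\frac M{\eta^2}.
\]
Since $\dot z=-e^{\ii\varphi}$, the third part of the drift is $-\Im\big(e^{\ii\varphi}\sum(z-c)^{-2}\big)$. The main terms cancel, which proves \eqref{eq:basic}.

\smallskip
For $\bar M$ take $k=0$. By \ref{F2}, the jumps contribute $\alpha^{-1}\Im(Y[I']-Y[I])(z)+O(L/W)$ to the drift. By \eqref{eq:E} and \eqref{eq:Esmall} the same cancellation occurs. Finally, $\sum q_r\psi_z(c_r)^2\le C/\eta$ for each of the two shapes.
\end{proof}

\subsection{The three stages}
From now on $\eta=\Im z_s$. The \emph{first stage} lasts until $\eta$ has dropped by the factor $\exp(\ell^{1/8})$. The \emph{second stage} lasts until $\eta=L^{1/2}$, and the \emph{third stage} until $s=L+y$. In the first two stages, the time integral of the first term of \eqref{eq:basic} is negligible.

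Put $h=\lfloor\ell^{1/8}\rfloor$. For each of the two processes count the irregular integers within $41\eta$ of $\Re z_s$, and divide by $\eta$. Let $\chi$ be the sum of the two results. We now let $\sigma$ occur also in the following situations:
\begin{itemize}
\item during the first two stages, the contribution of either process to $\int\chi\,ds/\eta$ reaches $\exp(-\ell^{1/100})$;
\item during the first stage, $|\bar M|$ exceeds $c_1h$, where $c_1$ is a small constant.
\end{itemize}
By Lemma~\ref{lem:flat} and Markov's inequality, the first situation has a negligible probability. Alignment gives $\bar M=\beta/(2\alpha)+o(1)=O(1)$ at the time $0$. In the first stage the quadratic variation of $\bar M$ is $O(\ell^{1/8})$. By Doob's inequality, the second situation has the probability $O(\ell^{-1/8})$.

\subsection{First stage: the difference becomes small}
Let $M^+$ and $M^-$ be the sums from Lemma~\ref{lem:basic} for $I\setminus(I'+h)$ and for $I'\setminus(I+h)$, with $z=z_s$. Put $\Phi=M^++M^-$. We claim that
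\begin{equation}\label{eq:stage1}
\E\Phi\text{ is negligible at the end of the first stage.}
\end{equation}

Let $D_d$ be the signed number of boxes by which $I$ exceeds $I'$ on the diagonal $d$. Consider the diagonals on which the top box of $I'$ lies in $U$, and let $\psi_d$ be the value of $\psi_z$ at the content of this box. Up to negligible errors,
\[
\bar M=\sum\psi_dD_d,\qquad M^\pm=\sum\psi_d(\pm D_d-h)_+.
\]
The total weight $S=\sum\psi_d$ is of order $1$. The \emph{central} diagonals, those within $20\eta$ of $\Re z$, carry at least $\frac9{10}$ of it. We choose $c_1\le S/8$.

Suppose that the diagonals with $D_d\le h/2$ have the weight at least $S/4$. Then at least $c\eta$ of them are central, and all but $C\chi\eta$ of those satisfy the hypothesis of \ref{R} for $I$. The peak provided by \ref{R} is $O(R)=o(h)$ diagonals away, so $D_d<h$ there. Each peak is obtained $O(R)$ times. Hence the primed sum for $M^+$ is at least
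\[
c(1-C\chi)\eta/R^2.
\]
The same bound holds for $M^-$ if the diagonals with $D_d\ge-h/2$ have the weight at least $S/4$.

If the first of these two conditions fails, then the second holds, and up to negligible errors
\[
\bar M\ge M^+-M^-+\tfrac34S\cdot\tfrac h2-\tfrac14Sh.
\]
As $\bar M\le Sh/8$, we get $M^-\ge M^+$. The failure of the second condition is symmetric.

In all cases, up to terms with a negligible time integral, the drift of $\Phi$ is at most $-c\Phi/(R^2\eta)$. Initially $\Phi\pl1$, and over the first stage
\[
R^{-2}\int ds/\eta\ge c\,\ell^{1/40}.
\]
This proves \eqref{eq:stage1}.

\subsection{Second stage: the difference is removed}
During the second stage, and only before $\sigma$, we modify the dynamics. A peak of $I$ or of $I'$ is \emph{accelerated} if it does not belong to the other shape and its content is within $40\eta$ of $\Re z_s$. Such a peak is removed, from its own shape only, at the additional rate
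\[
\frac\kappa\eta\cdot\frac{q_r}\alpha,\qquad\text{where }\kappa=\ell^{-1/2}.
\]
These extra jumps do not increase any of the sums $M$ of Lemma~\ref{lem:basic}. So \eqref{eq:basic} remains valid and $\E\Phi$ remains negligible.

Put
\[
M_0=\sum_{(I\triangle I')\cap U}\psi_{z_s}(c),\qquad Q=\frac1\eta\sum_{r\text{ accelerated}}q_r.
\]
The extra jumps lower the drift of $M_0$ by at least $c\kappa Q/\eta$.

\subsubsection*{The cost}
Suppose that the rates $a_r$ of a jump process are multiplied by predictable factors $1+u_r\ge1$, which may depend on additional randomness. By Girsanov's formula and convexity, the relative entropy of the new law with respect to the old one is at most $\E\int\sum a_ru_r^2\,ds$. For each of our two processes this is at most $C\kappa^2\,\E\int Q\,ds/\eta$.

At the beginning of the stage $M_0\le\Phi+Ch$, and $M_0$ never becomes negative. Therefore $\kappa\,\E\int Q\,ds/\eta\le Ch$, and the entropy is $O(\kappa h)=O(\ell^{-3/8})$.

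By Pinsker's inequality, the law of each process changes by $O(\ell^{-3/16})$ in total variation. After the first stage, each reason for stopping concerns a single process. So for the modified dynamics we still have
\begin{equation}\label{eq:sigma}
\mathbb P(\sigma\le L+y)\le C\ell^{-1/8}.
\end{equation}

\subsubsection*{The effect}
Split $M_0=M_{\rm near}+M_{\rm far}$ according to whether $|c-\Re z_s|\le20\eta$. Each diagonal carries at most $h$ boxes of $I\triangle I'$ which are not counted in $\Phi$. If the top box of one shape on some diagonal is missing from the other shape, then so is each peak above this box. Hence \ref{R} gives
\begin{equation}\label{eq:near}
M_{\rm near}\le\Phi+Ch(R^2Q+\chi).
\end{equation}

Let $a(\xi)$ be the value of $\E M_0$ at the time when $\eta=e^{-\xi}$. By \eqref{eq:basic} it is nonincreasing in $\xi$, up to negligible errors.

For a far box we have $\psi_{z_s}(c)\le\frac1{10}\psi_{z_s+19\ii\eta}(c)$. Apply Lemma~\ref{lem:basic}, with the constant shift $u=19\eta$, starting from the earlier time $s'$ at which $\Im z_{s'}=20\eta$. At that time $\psi_{z_{s'}+\ii u}\le2\psi_{z_{s'}}$. Since $\log20<3$, up to a negligible error we get
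\[
\E M_{\rm far}\le\tfrac15\,a(\xi-3).
\]

Put $\kappa'=c\kappa/(hR^2)$, which is of order $\ell^{-29/40}$. Integrate the drift of $M_0$ over a unit interval of $\xi$ and use \eqref{eq:near}. Again up to negligible errors,
\[
a(\xi+1)\le a(\xi-3)-\kappa'\big(a(\xi+1)-\tfrac15a(\xi-3)\big).
\]
Thus each interval of length $4$ multiplies $a$ by at most $1-\kappa'/2$. The second stage contains at least $c\ell$ such intervals, and $\kappa'\ell\ge c\,\ell^{11/40}$. Consequently,
\begin{equation}\label{eq:stage2}
\E M_0\text{ is negligible at the end of the second stage.}
\end{equation}

\subsection{Third stage: the agreement persists}
We return to the original rates. The drift of $M_0$ is at most $\ell^C(M_0/\eta^2+L/W)$, where $C$ does not depend on $A$. For large $A$ we have $\int\ell^C\eta^{-2}\,ds\le1$, while $\ell^CL^2/W$ is negligible.

By \eqref{eq:stage2} and the maximal inequality for nonnegative supermartingales, the probability that $M_0$ reaches $c/y$ during this stage is negligible. For $|s-L|\le y$, a single box of $I\triangle I'$ with $|c|\le y$ would contribute at least $c/y$ to $M_0$.

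By \eqref{eq:sigma}, the modified processes agree in the required window with probability $1-O(\ell^{-1/8})$. Their laws are within $O(\ell^{-3/16})$ of the original ones. This proves Proposition~\ref{prop:key}.\qed

\section{Proof of the first main result, Theorem~\ref{theo:first}}\label{sec:proof1}

\subsection{Construction of the limit}\label{sec:limit}
Fix a finite set $F\subset\Z^2$. Let $P_{W,\varphi}$ be the law of the order in which the erosion of the reference state removes the boxes of $F$.

Consider any $p$-flat state with the angle $\varphi$ and with $L\le\omega(0)\le2L$. Initially $\beta>0$, because $v<1$. The jumps of $\beta$ are $O(1/L)$. By Lemma~\ref{lem:flat}, with high probability $\beta$ becomes nonpositive within the time $O(L)$, and at this moment the state is aligned and $p'$-flat.

Restart the clock at this moment. By Lemma~\ref{lem:flat}\ref{b}, with high probability the boxes of $F$ are removed at times $s$ with $|s-L|\le y$. Proposition~\ref{prop:key} shows that
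\begin{equation}\label{eq:anyflat}
\begin{gathered}
\text{the law of the order of removal on $F$}\\
\text{is within $C(\log W)^{-1/8}$ of $P_{W,\varphi}$ in total variation.}
\end{gathered}
\end{equation}

Let $W^2\le W'\le W^4$. Erode the reference state with the parameter $W'$ until $\omega(0)\le2L$. By Lemma~\ref{lem:flat}, applied with $W'$, the result is with high probability flat for the parameter $W$, with an exponent independent of $W$. Hence $P_{W',\varphi}$ is within $C(\log W)^{-1/8}$ of $P_{W,\varphi}$.

These errors are summable along the sequence $W^{2^k}$. So $P_{W,\varphi}$ converges to some law $P_\varphi$, and \eqref{eq:anyflat} holds with $P_\varphi$ in place of $P_{W,\varphi}$.

The laws $P_\varphi$ for different sets $F$ are consistent. They define a random linear order $\mathcal O_{\alpha,\varphi}$ on $\Z^2$, in which the boxes removed earlier are larger.

A flat state with $\omega(0)$ close to $3L/2$ still satisfies the assumptions of \eqref{eq:anyflat} after a fixed translation. This gives translation invariance. It also satisfies them with any angle within $1/W$ of $\varphi$. This gives continuity in $\varphi$.

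\subsection{From an arbitrary shape to a flat state}\label{sec:macro}
By \eqref{eq:Y} we have $\YY(z)=z-\int\nu(du)/(z-u)$ for a probability measure $\nu$. The imaginary part of \eqref{eq:liquid} reads
\[
\tau=(1-\tau)\int\frac{\nu(du)}{|\zeta-u|^2}.
\]
Two distinct solutions $\zeta,\zeta'$ would also satisfy
\[
\tau=(1-\tau)\int\frac{\nu(du)}{(\zeta-u)(\zeta'-u)}.
\]
The Cauchy--Schwarz inequality would then force $(\zeta-u)(\zeta'-u)>0$ for $\nu$-almost all $u$, which is impossible in the upper half-plane. So the solution is unique.

For $\tau\le\tau'\le1$ the same identity gives
\begin{equation}\label{eq:nondeg}
\Re\big(1-(1-\tau')\YY'(\zeta)\big)=\tau'-(1-\tau')\Re\int\frac{\nu(du)}{(\zeta-u)^2}>0.
\end{equation}

Erode $\lambda^{(n)}$ with $T=t$. By \eqref{eq:nondeg}, Lemma~\ref{lem:local} applies, with a constant $K$ independent of $n$, to all $z_0$ such that $z_0/t$ is close to $\zeta$.

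By \eqref{eq:nondeg} and the implicit function theorem, there is $\varepsilon>0$ with the following property for large $n$. Each pair $(z,s)$ with
\[
|z-xt|\le2\varepsilon t,\qquad|s-(1-\tau)t|\le\varepsilon t
\]
satisfies $z=z_0-sY_0(z_0)$ for such a point $z_0$. The function $w(z,s)=Y_0(z_0)$ has the Lipschitz constant $O(1/t)$, and it tends to $\YY(\zeta)$ when $(z,s)/t\to(x,1-\tau)$.

Put $W=\sqrt t$ and $\Lambda=\ell^2$. The simultaneous version of Lemma~\ref{lem:local} shows that the following holds with high probability.

\begin{enumerate}[label=($*$),leftmargin=*]
\item\label{star} Take any time with $|s-(1-\tau)t|\le\varepsilon t$ and any box with $|c-xt|\le\varepsilon t$. Translate this box to the origin and change the unit of time so that the field is divided by $|w(c,s)|$. The resulting state is $5$-flat with the angle $\arg w(c,s)$.
\end{enumerate}

\subsection{End of the proof}
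Translate $\Box_n$ to the origin. By \eqref{eq:box}, this box is removed at the time $(1-\tau+o(1))t$ in probability. Let $s_0$ be the first time at which $\omega_s(0)\le2L$.

Fix $0<\varepsilon'<\varepsilon$ and suppose that $s_0\le(1-\tau-\varepsilon')t$. By \ref{star} and Lemma~\ref{lem:flat}\ref{b}, with high probability $\Box_n$ is then removed before the time $(1-\tau-\varepsilon')t+O(L)$. The probability of this event tends to $0$. Hence $s_0/t\to1-\tau$ in probability.

With probability tending to $1$, the state at the stopping time $s_0$ is therefore flat and satisfies $L\le\omega(0)\le2L$. Its angle $\varphi_n$ tends to $\varphi$ in probability. By the strong Markov property and \eqref{eq:anyflat}, the conditional law of the order of removal on $F$ is $P_{\varphi_n}+o(1)$. The continuity of $P_\varphi$ completes the proof.\qed

\subsection{The position of the box}\label{sec:position}
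Inequality \eqref{eq:nondeg} holds for each $\zeta$ in the upper half-plane, with $1-\tau=\Im\zeta/\Im\YY(\zeta)$. So Lemma~\ref{lem:local} shows that at each time $(1-\tau)t$ the rescaled field has a deterministic limit on an open set. Consequently, the rescaled profile of the boxes with entries at most $\tau n$ converges in probability to a deterministic function $\Omega_\tau$.

By \ref{star} and repeated use of Lemma~\ref{lem:flat}\ref{b}, the value $\Omega_\tau(x)$ is strictly increasing in $\tau$ near a liquid point. Thus \eqref{eq:box} holds for each sequence of boxes whose rescaled positions converge to $(x,\Omega_\tau(x))$.

\section{Background and history of the result: Jack characters}\label{sec:background}

\subsection{Jack characters and random Young diagrams}
The Jack character $\Ch_\pi(\lambda)$ is a normalized coefficient of the Jack polynomial $J^{(\alpha)}_\lambda$ in the basis of power sums \cite{Lassalle}. Czy\.zewska-Jankowska and \'Sniady \cite{CJS} proved the equivalence of two formulas for its top-degree part, and listed deformed random Young diagrams among their motivations. A formula in all degrees was later found by Ben Dali and Do\l\k{e}ga \cite{BDD}.

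Asymptotic information on these characters leads to limit shapes and to Gaussian fluctuations. This was shown by Do\l\k{e}ga and F\'eray \cite{DF} for the Jack--Plancherel measure, and by Do\l\k{e}ga and \'Sniady \cite{DS} in much greater generality. However, $\Ch_\pi$ with a fixed $\pi$ is a global observable of the diagram. It does not reveal the arrangement of individual boxes, which is our subject here.

\subsection{Local limits}
For $\alpha=1$, limit surfaces of tableaux go back to Biane \cite{Biane} and to Pittel and Romik \cite{PR}; see also Sun \cite{Sun}. Borodin, Okounkov and Olshanski \cite{BOO} found the discrete sine process in the bulk of Plancherel diagrams.

The closest predecessor of Theorem~\ref{theo:first} is the work of Borga, Boutillier, F\'eray and M\'eliot \cite{BBFM}. They proved a local limit theorem for uniform tableaux whose shapes are dilations of a fixed diagram. Their proof starts from the determinantal formula of Gorin and Rahman \cite{GR}, and the limit is built from Boutillier's bead process \cite{Boutillier}. Analogous universality theorems, also tied to a determinantal model, are due to Gorin and Petrov \cite{GP} for noncolliding walks and to Aggarwal \cite{Aggarwal} for lozenge tilings. For Dyson Brownian motion see Landon, Sosoe and Yau \cite{LSY}.

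For general $\alpha$ no determinantal formula is available. Global fluctuations of related lattice models were found in \cite{BGG,Huang,GH}, and edge limits in \cite{GuH,Xu}. We know of no earlier local limit theorem for Jack tableaux of a prescribed shape with $\alpha\ne1$.

\subsection{The second main result: restriction of a Jack character}
Let $|\lambda|=n$ and $m\le n$. Let $\mu$ be the random diagram formed by the entries $1,\dots,m$ of the Jack tableau of shape $\lambda$. Its law is characterized by the identities
\[
\E\,\frac{\Ch_\pi(\mu)}{m(m-1)\cdots(m-|\pi|+1)}=\frac{\Ch_\pi(\lambda)}{n(n-1)\cdots(n-|\pi|+1)},\qquad|\pi|\le m,
\]
which follow from the Pieri rule. For $\alpha=1$, the diagram $\mu$ labels a random irreducible component of the restriction of the representation $\lambda$ from $\mathfrak S_n$ to $\mathfrak S_m$.

\begin{theorem}[The second main result]\label{theo:second}
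For each $\alpha>0$ and $\varphi\in(0,\pi)$ there is a stationary random set $\mathcal S_{\alpha,\varphi}\subset\Z$ with the following property.

Let $\lambda^{(n)}$ be as in Section~\ref{sec:liquid}, let $(x,\tau)$ be a liquid point with the angle $\varphi$, and let $m/n\to\tau$. Let $\mu$ be the random subdiagram of $\lambda^{(n)}$ with $m$ boxes defined above. Assume that the diagonal $d_n$ crosses the boundary of $\mu$ at the content $(x+o(1))t$ in probability. Then
\[
\{\mu_i-i-d_n:i\ge1\}\longrightarrow\mathcal S_{\alpha,\varphi}
\]
in the sense of finite-dimensional distributions.
\end{theorem}

By conditioning, both theorems extend to random shapes which satisfy the assumptions of Section~\ref{sec:liquid} in probability. For $\alpha=1$ and Plancherel shapes, a comparison with \cite{BOO} identifies $\mathcal S_{1,\varphi}$ as the discrete sine process with the density $\varphi/\pi$.

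\subsection{Origins of the method}
The description of the branching by the function \eqref{eq:Y} is due to Kerov \cite{Kerov}. Equations of the type \eqref{eq:burgers} were used by Huang \cite{Huang} and by Gorin and Huang \cite{GH}. Lemma~\ref{lem:local} follows the method of characteristics of Huang and Landon \cite{HL}. Here we also track the derivative of the field, in order to reach scales below $\log W$.

The coupling in Section~\ref{sec:coupling} is Liggett's basic coupling \cite{Liggett}. Forcing two copies together by a change of measure is the asymptotic coupling known from stochastic partial differential equations, see Hairer \cite{Hairer}. Spreading a perturbation over many scales is the Mermin--Wagner idea. What makes these tools work together is Lemma~\ref{lem:basic}: for each $\alpha>0$, the Poisson-weighted difference of two erosions is almost a supermartingale.

\subsection{Outlook into the future}
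Our construction gives no formula for the correlations of $\mathcal O_{\alpha,\varphi}$ or of $\mathcal S_{\alpha,\varphi}$. It would be interesting to find one, and to see whether non-oriented maps play a role in it. We do not treat the boundary of the liquid region. The positivity conjectures of Goulden and Jackson discussed in \cite{CJS} are not affected by our results.

\section{Proof of the second main result, Theorem~\ref{theo:second}}\label{sec:proof2}

\subsection{Construction of the limit}
The set $\{\mu_i-i\}$ records the descending steps of the profile, indexed by the diagonals. Fix a finite range of diagonals around the diagonal $0$, and call the sequence of the steps in this range the \emph{word} of a shape. The word does not change under translations by $(k,k)$.

Consider a $p$-flat state with $\omega(0)=O(L)$. A translation by $(1,1)$ changes $\beta$ by at most $2\pi(\alpha+1)$. Hence some translate by $(k,k)$ with $k=O(L)$ is aligned, and it is still flat. By Proposition~\ref{prop:key} and Lemma~\ref{lem:flat}\ref{b}, the law of the word at the time $L$ is within $C\ell^{-1/8}$ of the corresponding law for the reference state.

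Let $W^2\le W'\le W^4$. With high probability, the reference state with the parameter $W'$, eroded until the time $(W')^{1/3}-L$, is a state of this kind. As in Section~\ref{sec:limit}, the reference laws therefore converge. Their limits are consistent, stationary and continuous in $\varphi$. They define $\mathcal S_{\alpha,\varphi}$.

\subsection{End of the proof}
Erode $\lambda^{(n)}$ as in Section~\ref{sec:macro}, so that $L=t^{1/6}$. Stop when $m'=m+\lfloor KtL\rfloor$ boxes remain, where $K$ is a large constant. Take the top box on the diagonal $d_n$ as the origin. Since $m'-m=o(t^2)$, its content is $(x+o(1))t$ in probability.

By \ref{star}, after a change of the unit of time, the state is flat with probability tending to $1$. Its angle tends to $\varphi$, and its parameter $T$ is of order $t$.

Restart the clock and put $s_1=T(1-m/m')$. For large $K$ we have $L\le s_1\le CL$. By Lemma~\ref{lem:flat}, at the time $s_1-L$ the state is flat and $\omega(0)=O(L)$. Hence the law of the word at the time $s_1$ converges to the required limit.

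It remains to pass from the time $s_1$ to the size $m$. The jump times are independent and uniform. So the time at which exactly $m$ boxes remain differs from $s_1$ by $O(\sqrt{tL}/t)=O(t^{-5/12})$ in probability.

By flatness and \ref{F2}, the rates on the diagonals of our range are $\pl1$. Thus the probability that the word changes within the time $t^{-1/3}$ of $s_1$ tends to $0$. The word of $\mu$ has therefore the same limit.\qed

\begin{thebibliography}{BBFM25}

\bibitem[Agg23]{Aggarwal} A.~Aggarwal, \emph{Universality for lozenge tiling local statistics}, Ann. of Math. 198 (2023).

\bibitem[BBFM25]{BBFM} J.~Borga, C.~Boutillier, V.~F\'eray, P.-L.~M\'eliot, \emph{A determinantal point process approach to scaling and local limits of random Young tableaux}, Ann. Probab. 53 (2025).

\bibitem[BDD23]{BDD} H.~Ben Dali, M.~Do\l\k{e}ga, \emph{Positive formula for Jack polynomials, Jack characters and proof of Lassalle's conjecture}, arXiv:2305.07966.

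\bibitem[BGG17]{BGG} A.~Borodin, V.~Gorin, A.~Guionnet, \emph{Gaussian asymptotics of discrete $\beta$-ensembles}, Publ. Math. IH\'ES 125 (2017).

\bibitem[Bia98]{Biane} P.~Biane, \emph{Representations of symmetric groups and free probability}, Adv. Math. 138 (1998).

\bibitem[BOO00]{BOO} A.~Borodin, A.~Okounkov, G.~Olshanski, \emph{Asymptotics of Plancherel measures for symmetric groups}, J. Amer. Math. Soc. 13 (2000).

\bibitem[Bou09]{Boutillier} C.~Boutillier, \emph{The bead model and limit behaviors of dimer models}, Ann. Probab. 37 (2009).

\bibitem[CJ\'S16]{CJS} A.~Czy\.zewska-Jankowska, P.~\'Sniady, \emph{Bijection between oriented maps and weighted non-oriented maps}, arXiv:1611.02012.

\bibitem[DF16]{DF} M.~Do\l\k{e}ga, V.~F\'eray, \emph{Gaussian fluctuations of Young diagrams and structure constants of Jack characters}, Duke Math. J. 165 (2016).

\bibitem[D\'S19]{DS} M.~Do\l\k{e}ga, P.~\'Sniady, \emph{Gaussian fluctuations of Jack-deformed random Young diagrams}, Probab. Theory Related Fields 174 (2019).

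\bibitem[Fre75]{Freedman} D.~Freedman, \emph{On tail probabilities for martingales}, Ann. Probab. 3 (1975).

\bibitem[GH24]{GH} V.~Gorin, J.~Huang, \emph{Dynamical loop equation}, Ann. Probab. 52 (2024).

\bibitem[GP19]{GP} V.~Gorin, L.~Petrov, \emph{Universality of local statistics for noncolliding random walks}, Ann. Probab. 47 (2019).

\bibitem[GR19]{GR} V.~Gorin, M.~Rahman, \emph{Random sorting networks: local statistics via random matrix laws}, Probab. Theory Related Fields 175 (2019).

\bibitem[GuH19]{GuH} A.~Guionnet, J.~Huang, \emph{Rigidity and edge universality of discrete $\beta$-ensembles}, Comm. Pure Appl. Math. 72 (2019).

\bibitem[Hai02]{Hairer} M.~Hairer, \emph{Exponential mixing properties of stochastic PDEs through asymptotic coupling}, Probab. Theory Related Fields 124 (2002).

\bibitem[HL19]{HL} J.~Huang, B.~Landon, \emph{Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials}, Probab. Theory Related Fields 175 (2019).

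\bibitem[Hua21]{Huang} J.~Huang, \emph{$\beta$-nonintersecting Poisson random walks: law of large numbers and central limit theorems}, Int. Math. Res. Not. (2021).

\bibitem[Ker00]{Kerov} S.~Kerov, \emph{Anisotropic Young diagrams and Jack symmetric functions}, Funct. Anal. Appl. 34 (2000); numbering as in arXiv:math/9712267.

\bibitem[Las09]{Lassalle} M.~Lassalle, \emph{Jack polynomials and free cumulants}, Adv. Math. 222 (2009).

\bibitem[Lig76]{Liggett} T.~Liggett, \emph{Coupling the simple exclusion process}, Ann. Probab. 4 (1976).

\bibitem[LSY19]{LSY} B.~Landon, P.~Sosoe, H.-T.~Yau, \emph{Fixed energy universality of Dyson Brownian motion}, Adv. Math. 346 (2019).

\bibitem[PR07]{PR} B.~Pittel, D.~Romik, \emph{Limit shapes for random square Young tableaux}, Adv. in Appl. Math. 38 (2007).

\bibitem[Sun18]{Sun} W.~Sun, \emph{Dimer model, bead model and standard Young tableaux: finite cases and limit shapes}, preprint, 2018.

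\bibitem[Xu26]{Xu} J.~Xu, \emph{Airy limit for the Jack process and topological expansion}, arXiv:2609.03532.

\end{thebibliography}

\end{document}
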